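# The Kähler–Ricci flow is Gromov–Hausdorff continuous through flips and divisorial contractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Song and Tian's conjecture that the Kähler–Ricci flow on a projective variety passes through flips and divisorial contractions continuously in the Gromov–Hausdorff topology. The result holds in every dimension and at every surgery. Each time slice is homeomorphic to the variety that carries it. If the flow reaches a good minimal model, singular or not, the normalized flow converges to the canonical model.

## 1. Introduction

Let $X_0$ be a $\mathbb Q$-factorial projective klt variety of dimension $n$, for example a projective manifold. Let $\omega_0$ be a Kähler form in the class of an ample $\mathbb Q$-divisor. Song and Tian [ST] constructed a solution of
$$\partial_t\omega_t=-\operatorname{Ric}(\omega_t)$$
that follows the minimal model program with scaling. As they do, we assume that each contraction is extremal.

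There are times $0=T_0<T_1<\cdots$ such that the flow lives on a klt variety $X_i$ for $T_i<t<T_{i+1}$. At a surgery time $T_i$ it lives on the middle term of
$$X_{i-1}\longrightarrow Y_i\longleftarrow X_i ,$$
which is a flip or a divisorial contraction (in which case $X_i=Y_i$). Let $(0,T_*)$ be the union of these intervals and surgery times. Let $Z_t$ be the variety carrying $\omega_t$. Let $\mathcal Z_t$ be the metric completion of a Zariski open set on which $\omega_t$ is a smooth Kähler metric.

The following statements were conjectured in [ST, §6.2] as part of the analytic minimal model program.

**Main Theorem.**

**(A)** *For every $t\in(0,T_*)$, the identity extends to a homeomorphism $\mathcal Z_t\to Z_t$.*

**(B)** *The map $t\mapsto\mathcal Z_t$ is Gromov–Hausdorff continuous on $(0,T_*)$. In particular it is continuous from both sides at every flip and every divisorial contraction.*

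**(C)** *Suppose the flow reaches a variety $X$ with $K_X$ semiample, and let $f:X\to Y$ be the map to the canonical model. As $t\to\infty$, $(X,\omega_t/t)$ converges in the Gromov–Hausdorff sense to the metric completion of the twisted Kähler–Einstein metric $\omega_{\rm can}$. This completion is homeomorphic to $Y$. If $Y$ is a point, then $(X,\omega_t)$ converges to the completion of the Ricci-flat metric in its class, which is homeomorphic to $X$.*

The hypothesis of (C) is automatic for varieties of general type [BCHM].

### Previous results

- *Continuity through a surgery* was proved for surfaces by Song–Weinkove [SW], and in symmetric examples such as [SY]. Chen–Hallgren–Lavoyer [CHL] record it as open in higher dimensions, even when both varieties are smooth.
- *The incoming side of the first singularity of a smooth flow* was settled in 2026. Li–Zhang [LZ1], [LZ2, Theorem A.1] proved that the noncollapsed limit is unique and is the metric completion. Jian–Song [JS] proved that the limit is homeomorphic to the contraction. See also [ZZ].
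- *Infinite time on smooth minimal models* is due to B. Wang [WaB] for general type and to Lee–Tosatti–Zhang [LTZ] in general, using Székelyhidi [Sz]. On singular minimal models of intermediate Kodaira dimension, Eyssidieux–Guedj–Zeriahi [EGZ2] proved convergence of currents assuming a regularity conjecture for the semi-flat current.
- *Singular Kähler–Einstein metrics* on klt spaces define RCD spaces homeomorphic to the variety, by Guo–Song–Sturm [GSS].

What is new here is the outgoing side of every surgery, the incoming side on singular varieties, the topology of the singular time slices, and the limit on singular minimal models. We do not treat nonprojective Kähler spaces, or the finite-time collapse of a Mori fibre space at $T_*$.

### Method

The proof uses no Ricci curvature bound and no upper bound on scalar curvature. It has three main steps.

1. A counting argument on a branched cover identifies metric completions (§3).
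2. The heat equation along the singular flow satisfies the sharp gradient estimate (§4). The Hessian integrability needed for this comes from the concavity of the flow in its initial potential.
3. No shortcuts form at a singular time (§6). Near a geodesic the flow almost splits off a complex line. A shortcut would give a nonnegative function on $\mathbb R$ with second derivative at most $-c<0$.

Several ideas are borrowed. The barriers go back to Tsuji, and semiconcavity in time appears in [GLZ]. Viewing distance functions through $i\partial u\wedge\bar\partial u\le\omega$ follows Y. Li [Li]. The estimates of Theorem 4.1 are known for smooth flows, by work of Hamilton, Q. S. Zhang and Bamler [Ba]. Almost splitting is an idea of Cheeger–Colding.

## 2. Preliminaries

We write $dd^c=i\partial\bar\partial$, $\Delta=\operatorname{tr}_\omega dd^c$, $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$. Lengths are normalized so that a real function $u$ is 1-Lipschitz exactly when $|\partial u|\le1$, that is, $i\partial u\wedge\bar\partial u\le\omega$. Removing a proper subvariety from a Kähler manifold does not change distances. An "$L^p$ density" is taken with respect to a smooth volume form on a resolution, with $p>1$. Put
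$$\mathcal E(\omega')=\operatorname{tr}_\omega\omega'-n-\log(\omega'^n/\omega^n)\ge0 .$$

### 2.1 Quoted results

On one stage $X=X_i$, $(a,b)=(T_i,T_{i+1})$, the flow has the form
$$\omega_t=\theta_t+dd^c\varphi_t,\qquad \theta_t=\theta_a+(t-a)\chi,\qquad \dot\varphi=\log(\omega_t^n/\Omega).\tag{2.1}$$
Here $\Omega$ is an adapted measure, which has $L^p$ density, and $\chi=dd^c\log\Omega$. Changing $\varphi$ by a smooth function, we may take any one form $\theta_r$ to be Kähler, or pulled back from a Kähler form on $Y_j$ if $r=T_j$. For rational $r$ we use a multiple of a Fubini–Study form.

**(S1)** ([ST, §§3–5], [BG].) For $b'<b$, the potential is bounded on $X\times[a,b']$ and $\dot\varphi\le C/(t-a)$ there. It is smooth on $X_{\rm reg}\times(a,b)$. On compact subintervals of $(a,b)$, $\omega_t$ is bounded above and below by a Fubini–Study form times powers of the distance to $X_{\rm sing}$. The flow can be restarted at a rational $s\in(a,b)$ from any bounded $\theta_s$-psh function with volume form at most $C\Omega$. The new solution has the same properties and attains its initial value locally uniformly on $X_{\rm reg}$.

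**(S2)** ([ST, §5].) Surgery times $T$ are rational, and the potentials are bounded up to $T$. The three varieties share a smooth Zariski open set $X^\circ$, equal to the full preimage of an open set of $Y_i$. On $X^\circ$ the flow converges smoothly to a Kähler metric as $t\uparrow T$, and the potentials converge locally uniformly as $t\downarrow T$. Since discrepancies do not decrease, the adapted measures after and before the surgery satisfy $\Omega^+\le C\Omega^-$.

**(S3)** ([EGZ1], [CGZ].) On a normal projective variety, a bounded potential in a rational ample class is continuous if its Monge–Ampère measure has $L^p$ density. In an ample class on a klt variety, the solution with measure $c\,\Omega$ is smooth on the regular part. For semipositive big classes on a fixed manifold, the oscillation of a solution is controlled by an upper bound for the reference form and the $L^p$ norm of the normalized density [DGG]. The current $\omega_{\rm can}$ has continuous potentials and $L^p$ density, and is Kähler on a Zariski open set [EGZ2, §2].

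**(S4)** ([GPSS], [GT].) On a fixed compact Kähler manifold, consider Kähler metrics with bounded class whose normalized volume measures $\mu$ have densities bounded in $L^p$. They satisfy a uniform Sobolev inequality, for some $\beta>1$:
$$\|u\|^2_{L^{2\beta}(\mu)}\le C\int(|\partial u|^2+u^2)\,d\mu .$$

**(S5)** (Small perturbations, [WaY].) Suppose a smooth parabolic equation is uniformly parabolic near a smooth solution. A viscosity solution that is sufficiently $C^0$-close to this solution on a cylinder is smooth, and $C^\infty$-close to it, on a smaller cylinder.

By (S5), *the flow is smooth on $X^\circ$ across a surgery time $T$.* Indeed, on a small ball take a smooth solution $\varphi'$ with $\varphi'_T=\varphi_T$, and extend its metrics $\omega'_t$ smoothly to $t<T$. The function $w=\varphi-\varphi'$, extended by zero to $t<T$, is a viscosity solution of $\dot w=\log((\omega'+dd^cw)^n/\omega'^n)$. It is arbitrarily small on cylinders of fixed size ending just after $T$.

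At times other than surgery times we take $X^\circ=X_{\rm reg}$.

### 2.2 Maximum principles

Put $U^r=\varphi+(r-t)\dot\varphi$. From $\ddot\varphi=-R$ and $dd^c\dot\varphi=-\operatorname{Ric}-\chi$ we get
$$\theta_r+dd^cU^r=\omega-(r-t)\operatorname{Ric},\qquad \Box U^r=\operatorname{tr}\theta_r-n,\qquad \Box\dot\varphi=\operatorname{tr}\chi.\tag{2.2}$$
If $dd^cG=\omega^++\omega^--2\omega$ and $\dot G=\log\big((\omega^+)^n(\omega^-)^n/(\omega^n)^2\big)$, then
$$\Box G=-\mathcal E(\omega^+)-\mathcal E(\omega^-)\le0.\tag{2.3}$$

**Lemma 2.1.** *Let $a\le s<t_1<b$, and let $N\subset X_{\rm reg}$ be Zariski open, with $N=X^\circ$ if $s=a$. Let $G$ be continuous and bounded above on $N\times[s,t_1]$. If $G_s\le0$, and $\Box G\le0$ wherever $G>0$, then $G\le0$.*

*Proof.* Choose a $\theta_s$-psh function $\rho_0$ that is smooth on $N$ and tends to $-\infty$ along $X\setminus N$. Put $\Psi=\rho_0-U^s-(n+1)t$. Then $\Box\Psi\le-1$ by (2.2). By (S1), $U^s\ge-C$, so $\Psi$ is bounded above and tends uniformly to $-\infty$ along $X\setminus N$. Apply the classical maximum principle to $G+\delta\Psi$ and let $\delta\to0$. ∎

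A subsolution $\varphi'$ of (2.1) satisfies $\Box(\varphi'-\varphi)\le0$, so bounded subsolutions obey the comparison principle.

**Lemma 2.2.** *On each stage $R\ge-n/(t-a)$. On each compact subinterval of $(0,T_*)$ there is a bound $R\ge-\kappa$.*

*Proof.* Translate so that $a=0$. For $\lambda$ near 1, the function $\varphi^\lambda_t=\lambda\varphi_{t/\lambda}+nt\log\lambda$ solves (2.1) with reference form $\lambda\theta_0+t\chi$. By (2.3) and Lemma 2.1, $\varphi^{1+\eta}+\varphi^{1-\eta}\le2\varphi$. Dividing by $\eta^2$ and letting $\eta\to0$ gives $t^2\ddot\varphi\le nt$.

Near a surgery time $T$, consider on $X^\circ$ the function
$$G_t=\int_0^h\log\frac{\omega_{t+r}^n}{\omega_{t-r}^n}\,dr=-\int_{-h}^h(h-|r|)R_{t+r}\,dr .$$
It satisfies (2.3) with $\omega^\pm=\omega_{t\pm h}$. It is a bounded function plus a nonnegative multiple of $\log(\Omega^+/\Omega^-)$, so it is bounded above. At a fixed time $T-\delta$ the first assertion gives $G\le\kappa h^2$ for small $h$. Lemma 2.1, applied on each side of $T$, propagates this inequality to time $T+\delta$. Now let $h\to0$. ∎

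Since $\varphi$ is bounded and $\ddot\varphi\le\kappa$, the function $\dot\varphi$ is bounded on compact subintervals of $(a,b)$. Also $e^{-\kappa t}\omega_t^n$ is nonincreasing. So the densities are bounded in $L^p$ locally uniformly on $(0,T_*)$, including across surgeries.

For a subvariety $S\supset X_{\rm sing}$, let $\rho=\log\sum|\sigma_j|^2\le-1$, where the $\sigma_j$ are sections of an ample bundle cutting out $S$. Put $\zeta_k=\zeta(-\rho/k)$, where $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$.

**Lemma 2.3.** *Let $\omega$ have bounded potentials and be Kähler on $X\setminus S$. Then $\int|\partial\zeta_k|^2\omega^n\le C/k$. If $\operatorname{codim}S\ge2$, then $\int|\rho||\Delta\zeta_k|\,\omega^n\to0$.*

*Consequently, for $s>a$ and $N=X_{\rm reg}$, Lemma 2.1 holds with "bounded above" replaced by "$G\le C|\rho|$", where $S=X_{\rm sing}$.*

*Proof.* On a log resolution $\pi$ we have $dd^c\rho=[E]-\eta$, with $\eta$ smooth and $E$ a divisor over $S$. Hence $\int|\Delta\rho|\,\omega^n$ is bounded in terms of the class of $\omega$, and
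$$\int_{X\setminus S}\Delta\rho\;\omega^n=-n\,E\cdot\pi^*[\omega]^{n-1}.$$
This vanishes if $\operatorname{codim}S\ge2$. Take a nonincreasing cutoff $\tilde\zeta$ that equals 1 near 0, vanishes on $[3,\infty)$, and has $\tilde\zeta'\le-c$ on $[1,2]$. Integration by parts gives
$$\frac ck\int_{k\le-\rho\le2k}|\partial\rho|^2\omega^n\le-\int\tilde\zeta(-\rho/k)\,\Delta\rho\;\omega^n .$$
The right side is bounded, and it tends to zero if $\operatorname{codim}S\ge2$. Both cutoff estimates follow.

For the last assertion, $G_+$ is a weak subsolution, so
$$\frac d{dt}\int\zeta_kG_+\omega^n\le C\int|\rho||\Delta\zeta_k|\,\omega^n+\kappa\int\zeta_kG_+\omega^n .$$
Gronwall's inequality and dominated convergence in $t$ give $G_+=0$. ∎

**Lemma 2.4.** *For every $t\in(0,T_*)$, $\omega_t$ has continuous potentials on $Z_t$ and dominates a Kähler form on $Z_t$.*

*Proof.* Continuity follows from (S3) at rational times, and then from the bound on $\dot\varphi$ at other times.

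For rational $r$, the parabolic Schwarz inequality gives $\Box\log\operatorname{tr}\theta_r\le C\operatorname{tr}\theta_r$. Take $r\in(a,b)$ and $[s,t_1]\subset(a,b)$, and set
$$G=(t-s)\log\operatorname{tr}\theta_r-A\big(U^r+n(t-s)+\sup|U^r|\big).$$
For large $A$ we have $\Box G\le0$, and (S1) gives $G\le C|\rho|$. By Lemma 2.3, $G\le0$. This bounds $\operatorname{tr}\theta_r$ on compact subintervals.

If $b$ is a surgery time, Lemma 2.1 now applies to the subsolution $\log\operatorname{tr}\theta_b-A(U^b+nt)$. Since $U^b\le C$ near $b$, we get $\theta_b\le C\omega_t$ up to $t=b$. ∎

### 2.3 Volumes and heat kernels

Let $K(x,t;y,s)$ be the minimal heat kernel on $X^\circ$, the limit of the Dirichlet kernels of an exhaustion. Put $\nu_{x,t;s}=K(x,t;\cdot,s)\,\omega_s^n$ and $P_{s,t}h(x)=\int h\,d\nu_{x,t;s}$. By Lemma 2.1, bounded solutions are unique. Hence $P1=1$, and $K$ does not depend on the Zariski open set. Comparison with the Dirichlet kernels gives, for $G\ge0$ and $J\ge0$,
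$$\Box G\ge J\ \Longrightarrow\ P_{s,t}G_s+\int_s^tP_{r,t}J_r\,dr\le G_t,\tag{2.4}$$
$$\Box^*G\ge J\ \Longrightarrow\ \int_s^t\!\!\int J\,\omega_r^n\,dr\le\int G_s\,\omega_s^n.\tag{2.5}$$

**Lemma 2.5.** *Let $\omega$ have bounded potentials in a semipositive big class and be Kähler on a Zariski open set. Assume the bounds of (S4) on a resolution. Then*
$$\mu(B(x,r))\ge c\,r^q\qquad(r\le1),\tag{2.6}$$
*and the completion is compact with bounded diameter. If these bounds hold along a flow on a bounded time interval, with $R\ge-\kappa$ and comparable total volumes, then*
$$K(x,t;y,s)\le C(t-s)^{-q}/\operatorname{Vol}.\tag{2.7}$$

*Proof.* On the resolution, Yau's theorem gives Kähler metrics $\omega_j$ whose classes converge to $[\omega]$ and whose densities converge in $L^p$. Both $\int\omega_j\wedge\omega^{n-1}$ and $\int\omega\wedge\omega_j^{n-1}$ tend to $\int\omega^n$. So the inequality $\operatorname{tr}_\omega\omega_j\ge n(\omega_j^n/\omega^n)^{1/n}$ is asymptotically an equality in $L^1$, and $\omega_j\to\omega$ in measure. By Scheffé's lemma,
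$$\omega_j\to\omega\quad\text{and}\quad\omega_j^{n-1}\to\omega^{n-1}\quad\text{in }L^1(\omega^n).\tag{2.8}$$

Thus (S4) passes to $\omega$ for compactly supported functions, and then for bounded Lipschitz functions by Lemma 2.3. Testing it on $(r-d(x,\cdot))_+$ gives $\mu(B_{r/2})^{1/\beta}\le Cr^{-2}\mu(B_r)$, and iteration gives (2.6). Compactness and the diameter bound follow by packing.

Estimate (2.7) is Moser iteration for Dirichlet solutions. The time dependence enters only through $\partial_t\omega^n\le\kappa\,\omega^n$. ∎

## 3. The topology of metric completions

**Theorem 3.1.** *Let $Y$ be a normal projective variety of dimension $m$. Let $\omega$ be a current in a Kähler class on $Y$ with continuous potentials and $L^p$ density. Suppose it dominates a Kähler form and is Kähler on a Zariski open set $Y^\circ\subset Y_{\rm reg}$. Then the completion $\hat Y$ of $(Y^\circ,\omega)$ is homeomorphic to $Y$.*

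*Proof.* The space $\hat Y$ is compact, and the identity extends to a Lipschitz surjection $\hat Y\to Y$. We must show that the fibre $\Sigma$ over a point $y$ is a single point.

By normality, $y$ has a decreasing basis of neighbourhoods $U$ with $U\cap Y^\circ$ connected. The fibre $\Sigma$ is the intersection of the closures of these sets in $\hat Y$, so it is connected. It therefore suffices to show that $\Sigma$ is finite.

Choose a finite map $g$, of degree $d$, from a neighbourhood of $y$ onto a polydisc, with $g^{-1}(0)=\{y\}$. Let $\phi$ be a continuous local potential of $\omega$. Suppose $\Sigma$ contains distinct points $y_0,\dots,y_d$. Choose Lipschitz functions $\eta_k:\hat Y\to[0,1]$ with disjoint supports and with $\eta_k=1$ near $y_k$. Summing over the fibres of $g$, put $w_k=g_*\eta_k$ and $\Phi=g_*\phi$. Then $\Phi$ is continuous and psh. Off a hypersurface, $w_k$ is locally Lipschitz and
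$$\sum_{k=0}^dw_k\le d,\qquad i\partial w_k\wedge\bar\partial w_k\le C\,dd^c\Phi .$$

For small $\delta$, the ball $B(y_k,c\delta)$ maps into the polydisc $D_\delta^m$ of radius $\delta$. The density of $\omega^m$ is in $L^p$, and a small negative power of the Jacobian of $g$ is integrable on a resolution. So (2.6) and Hölder's inequality give a fixed $N$ such that
$$w_k\ge1\text{ on a fraction at least }\delta^N\text{ of }D^m_\delta.\tag{3.1}$$

Consider a coordinate disc of radius $\delta$ in $D_\delta^m$ that is not contained in the hypersurface. By Jensen's formula, the Dirichlet energy of $w_k$ on this disc is at most
$$e_\delta=\frac{C}{|\log\delta|}\operatorname{osc}_{D^m_{\sqrt\delta}}\Phi=o\big(1/|\log\delta|\big).$$
The finitely many exceptional points are removable for $W^{1,2}$. By Trudinger's inequality, $w_k$ differs from its mean on the disc by more than $\varepsilon$ on a fraction at most $Ce^{-c\varepsilon^2/e_\delta}$.

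The energy bound survives averaging in the other variables. So we may average one variable at a time, and the same conclusion holds for the mean over $D_\delta^m$. For fixed $\varepsilon$, the exceptional fraction is eventually smaller than $\delta^N$. By (3.1), each $w_k$ then has mean at least $1-\varepsilon$. Hence $(d+1)(1-\varepsilon)\le d$, which is false for small $\varepsilon$. ∎

Together with Lemma 2.4, this proves **(A)**.

## 4. The heat equation along the singular flow

**Theorem 4.1.** *Let $a\le s<t<b$ with $s>0$, and let $h$ be bounded.*

1. *If $h$ is real, then $2(t-s)|\partial P_{s,t}h|^2\le\sup h^2$.*
2. *If $h$ is complex valued and locally Lipschitz on $X^\circ$, then*
$$|\partial P_{s,t}h|^2+\int_s^tP_{r,t}|\nabla\partial P_{s,r}h|^2\,dr\le P_{s,t}|\partial h|^2.\tag{4.1}$$
3. *Let $e\in T^{1,0}_xX^\circ$ with $|e|\le1$, and let $\xi=e(\log K)$, the derivative being taken in $x$. Then*
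$$\nu_{x,t;s}\{|\xi|>\lambda\}\le4\exp\big(-(t-s)\lambda^2/2\big).\tag{4.2}$$

*Proof.* For a solution of $\Box u=0$, put $\alpha=|\nabla^{1,0}\partial u|$ and $\beta=|\nabla^{0,1}\partial u|$. Then
$$\Box|\partial u|^2=-\alpha^2-\beta^2,\qquad\big|\partial|\partial u|^2\big|\le(\alpha+\beta)|\partial u|.\tag{4.3}$$

*Proof of (1).* By approximation and the semigroup property, we may assume that $s>a$ is rational and $h\in C_c^\infty(X_{\rm reg})$.

*Step 1: perturb the flow.* For small $|\varepsilon|$, let $\varphi^\varepsilon$ be the flow started at time $s$ from $\varphi_s+\varepsilon h$. By (2.3) and Lemma 2.1, $\varphi^\varepsilon$ is concave in $\varepsilon$. Lemma 2.1 also gives
$$|\varphi^\varepsilon-\varphi^{\varepsilon'}|\le|\varepsilon-\varepsilon'|\sup|h|,\qquad|\varphi^\varepsilon-\varphi-\varepsilon h|\le C|\varepsilon|(t-s).$$
For the second estimate, note that $\Box(\varphi^\varepsilon-\varphi-\varepsilon h)\le C|\varepsilon|$ and that $\varphi+\varepsilon h-C|\varepsilon|(t-s)$ is a subsolution of (2.1).

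Let $u^\varepsilon$ be the right derivative of $\varphi^\varepsilon$ in $\varepsilon$. By (S5) and Schauder estimates, the difference quotients converge locally smoothly for $t>s$. So $u^\varepsilon$ solves the heat equation of $\omega^\varepsilon$, and $|u^\varepsilon|\le\sup|h|$. By concavity, $u^\varepsilon\to u^0=P_{s,\cdot}h$ as $\varepsilon\downarrow0$.

Fix $(x_0,t_0)$ with $t<t_0<b$. The concave function $\varepsilon\mapsto\varphi^\varepsilon(x_0,t_0)$ is twice differentiable at almost every $\varepsilon$. It suffices to prove the estimate for $u=u^\varepsilon$ at such an $\varepsilon$. In the next two steps all operators refer to $\omega^\varepsilon$.

*Step 2: the mixed Hessian is integrable.* Fix $s'\in(s,t)$. Apply (2.3) and (2.4) to $2\varphi^\varepsilon-\varphi^{\varepsilon+\eta}-\varphi^{\varepsilon-\eta}\ge0$. Its value at $(x_0,t_0)$ is $O(\eta^2)$, while $\eta^{-2}\mathcal E(\omega^{\varepsilon+\eta})\to\beta^2/2$ as $\eta\downarrow0$. Fatou's lemma gives
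$$\int_{s'}^{t_0}P_{r,t_0}(\beta^2)(x_0)\,dr<\infty.\tag{4.4}$$
By the local Harnack inequality, the corresponding potential is finite and smooth at all earlier points.

*Step 3: reduce to logarithmic growth.* For $M>0$ put
$$z=(t-s')|\partial u|^2/M,\qquad G=M\log(1+z)+u^2/2 .$$
Using (4.3), $\Box u^2=-2|\partial u|^2$ and $2z\alpha\beta-\alpha^2\le z^2\beta^2$, we find
$$\Box G\le(t-s')\frac{2z\alpha\beta-\alpha^2-\beta^2}{(1+z)^2}\le(t-s')\,\beta^2\frac z{1+z}=:J_M .$$
The polynomial metric bounds in (S1) and the local Bernstein estimate give $|\partial u|^2\le Ce^{N|\rho|}$ on $[s',t_0]$. By (4.3), that estimate needs only bounds for the gradient and Laplacian of a cutoff. Hence $G\le C_M|\rho|$.

Lemma 2.3 now yields
$$G_t\le\tfrac12\sup h^2+\int_{s'}^tP_{r,t}J_M\,dr .$$
As $M\to\infty$ the integral tends to zero, by (4.4) and dominated convergence. Letting $s'\downarrow s$ proves (1).

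*Proof of (2).* For $h\in C_c^\infty(X^\circ)$ we have $P_{s,t}h=h+\int_s^tP_{r,t}\Delta_rh\,dr$. By (1), its gradient is bounded up to time $s$. So (4.3) and Lemma 2.1 give $P|\partial h|^2-|\partial Ph|^2\ge0$, and (2.4) applied to this difference gives (4.1). For general $h$, approximate by smoothings of $\zeta_kh$, using Lemma 2.3 and (2.7).

*Proof of (3).* Let $u=Ph$ with $0<\delta\le h\le1$. By (4.3), $\Box(|\partial u|^2/u)\le0$. Thus $(t-s')|\partial u|^2/u+u\log u$ is a bounded subsolution after any time $s'>s$. It follows that
$$(t-s)|\partial u|^2\le u^2\log(1/u).$$
Letting $h$ tend to the indicator of a set $A$ gives
$$\Big|\int_A\xi\,d\nu\Big|\le\nu(A)\sqrt{\log(1/\nu(A))/(t-s)}.$$
Apply this to compact subsets of $\{\pm\operatorname{Re}\xi>\lambda/\sqrt2\}$ and $\{\pm\operatorname{Im}\xi>\lambda/\sqrt2\}$. ∎

**Lemma 4.2.** *Fix $(x,t)$ and $e$ as in (3), and write $\nu_s=\nu_{x,t;s}$. There are $(1,0)$-vector fields $B_s$, $s<t$, with $|B_s|\le|e|$, such that for bounded Lipschitz $h$,*
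$$\int B_s(h)\,d\nu_s=e(P_{s,t}h)=\int h\,\xi\,d\nu_s,\tag{4.5}$$
$$\int_s^t\!\!\int|\nabla B|^2d\nu_r\,dr\le|e|^2-\int|B_s|^2d\nu_s.\tag{4.6}$$
*Moreover, for small $\tau$, with $C$ depending only on the constants in (2.7) and on $\kappa$,*
$$\int_{t-2\tau}^{t-\tau}\!\int|\partial_y\log K|^2d\nu_s\,ds\le C|\log\tau|.\tag{4.7}$$

*Proof.* Let $\nabla_t$ be the time derivative that preserves the metric. The form $\partial Ph$ solves $(\nabla_t-\Delta)\partial Ph=0$, where $\Delta$ is the symmetrized connection Laplacian. By Kato's inequality, the Dirichlet kernels of this system are dominated by the scalar ones. Their limit, paired with $e$, therefore has the form $KB$ with $|B|\le|e|$.

For bounded solutions the boundary contributions vanish in the limit, since $P1=1$. This gives (4.5). The field $KB$ solves the adjoint system, so
$$\Box^*\big(K(|e|^2-|B|^2)\big)=K|\nabla B|^2 ,$$
and (2.5) gives (4.6).

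Let $\Lambda$ be the supremum of $K$ over $s\in[t-2\tau,t-\tau]$. The function $G=K\log(\Lambda/K)+\kappa(t-\tau-s)K$ is nonnegative there, and $\Box^*G=|\partial K|^2/K+(R+\kappa)K$. By (2.5) and Jensen's inequality, the left side of (4.7) is at most $\log(\Lambda\operatorname{Vol})+\kappa\tau$. Now use (2.7). ∎

## 5. A convergence criterion, and continuity from the right

**Lemma 5.1.** *Let $f:N\to Y^\circ$ be a surjective holomorphic submersion with connected fibres. Let $\omega$ be a Kähler metric on $Y^\circ$ with compact completion $(\hat Y,d)$. Let $\omega_j$ be Kähler metrics on $N$ that satisfy (2.6) uniformly, with normalized densities bounded in $L^p$ of a fixed finite smooth measure. Assume:*

1. *$\omega_j\to f^*\omega$ as currents on $N$;*
2. *for each $y\in Y^\circ$ there are functions $w_j$, $(1+o(1))$-Lipschitz for $\omega_j$, that converge in measure to $d(y,f(\cdot))$.*

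*Then the completions of $(N,\omega_j)$ converge to $\hat Y$ in the Gromov–Hausdorff sense.*

*Proof.* Write $x_j\rightsquigarrow y$ if $u_j=d_j(x_j,\cdot)$ converges in measure to $d(y,f(\cdot))$.

We first show that every sequence has a subsequence with such a limit. The $u_j$ are bounded and satisfy $i\partial u_j\wedge\bar\partial u_j\le\omega_j$, so they are bounded in $W^{1,2}_{\rm loc}$. By (1), a subsequential limit has the form $u\circ f$ with $u$ 1-Lipschitz on $\hat Y$. For each $r>0$, the fixed measure of $B_j(x_j,r)$ is bounded below. So $u$ vanishes at some $y\in\hat Y$, and $u\le d(y,\cdot)$.

For the reverse inequality, apply (2) at a point $y'$ and pass to the limit in
$$|w_j(x)-w_j(x')|\le(1+o(1))\big(u_j(x)+u_j(x')\big).$$
This gives $|d(y',z)-d(y',y)|\le u(z)$. Letting $y'\to y$ shows that $u=d(y,\cdot)$.

If $x_j\rightsquigarrow y$ and $x_j'\rightsquigarrow y'$, then $|u_j-u_j'|\le d_j(x_j,x_j')\le u_j+u_j'$ shows that $d_j(x_j,x'_j)\to d(y,y')$.

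Finally, given $y\in Y^\circ$, choose $x_j$ with $w_j(x_j)\to0$. Any subsequential limit $y''$ satisfies $d(y,\cdot)\le d(y'',\cdot)$, so $x_j\rightsquigarrow y$. Thus a finite $\varepsilon$-net of $Y^\circ$ lifts to sets whose mutual distances converge and which are eventually $2\varepsilon$-nets. ∎

**Continuity from the right.** Let $T\in(0,T_*)$, and apply the lemma with $N=Y^\circ=X^\circ$ as $t\downarrow T$. The uniform bounds come from Lemmas 2.2 and 2.5, and the metrics converge locally smoothly. By (4.1), the functions $P_{T,t}\,d_T(y,\cdot)$ are 1-Lipschitz for $\omega_t$. They converge locally uniformly to $d_T(y,\cdot)$. Hence $\mathcal Z_t\to\mathcal Z_T$.

## 6. Continuity from the left

**Theorem 6.1.** *Let $T\in(a,b]$ with $T<T_*$. For $x_0,x_1\in X^\circ$ we have $d_t(x_0,x_1)\to d_T(x_0,x_1)$ as $t\uparrow T$.*

Given this theorem, Lemma 5.1 with $w_t=d_t(y,\cdot)$ completes the proof of **(B)**.

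*Proof.* Assume $x_0\ne x_1$. For $s<t<T$, the function $P_{s,t}d_s(x_0,\cdot)$ is 1-Lipschitz. The flow is smooth near $x_0$ and $x_1$ up to time $T$, and the diameters are bounded. So, as $s\uparrow T$, the values of this function at the two points are $o(1)$ and $d_s(x_0,x_1)+o(1)$, uniformly in $t$. Therefore $d_s(x_0,x_1)\le d_t(x_0,x_1)+o(1)$, and
$$\ell=\lim_{t\uparrow T}d_t(x_0,x_1)$$
exists. Local smooth convergence gives $0<\ell\le d_T(x_0,x_1)$.

Put $u=d_T(x_0,\cdot)$ and $\lambda=d_T(x_0,x_1)/\ell$. We must show that $\lambda\le1$.

### Step 1. A potential comparing $\omega_t$ with $\omega_T$

Set $Q=U^T-\varphi_T+\kappa(T-t)^2/2$. Since $\ddot\varphi\le\kappa$, we have $Q\ge0$. By (2.2), for $t$ near $T$,
$$dd^cQ=\omega_t-(T-t)\operatorname{Ric}-\omega_T,\qquad\Box Q\ge\operatorname{tr}\omega_T-n-1\ge|\partial u|^2-n-1.\tag{6.1}$$
Near $T$ we have $\dot\varphi\le C$. So $\varphi_t-Ct$ decreases to $\varphi_T-CT$, which is continuous. Dini's theorem then gives $\sup Q_t\to0$.

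### Step 2. Choice of scale

Let $\tau_0\to0$ along a sequence, whose index we suppress. Choose $t_*<T$ with $T-t_*\le\tau_0^2$ and $\sup Q_{t_*}\le\tau_0^2$. Choose a curve $\gamma\subset X^\circ$ from $x_0$ to $x_1$ with $\omega_{t_*}$-length $\ell+o(1)$. Let $\mu_{t_*}$ be normalized arclength on $\gamma$, and put
$$\mu_t=\int\nu_{x,t_*;t}\,d\mu_{t_*}(x),\qquad v_t=P_{T-\tau_0,t}\,d_{T-\tau_0}(x_0,\cdot).$$
Define a $(1,0)$-vector field $V$ and real vector fields $D_1,D_2$ by
$$Vh=\langle\partial h,\partial v\rangle,\qquad V=D_1+iD_2.$$

We have $|V|\le1$, and $v_{t_*}(x_1)-v_{t_*}(x_0)\to\ell$. Hence $D_1-\gamma'\to0$ in $L^2(\mu_{t_*})$, where $\gamma'$ is the unit tangent. By (4.1), the function $I(t)=\int|V|^2d\mu_t$ is nonincreasing, and $1-o(1)\le I\le1$.

Consider the intervals $[t_*-3\tau,t_*-\tau]$ with $\tau=3^{-k}\tau_0\ge\tau_0^2$ and $k\ge2$. There are at least $c|\log\tau_0|$ of them. On one of them, $I$ drops by an amount $\delta$ with
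$$\delta\,|\log\tau|\to0.\tag{6.2}$$

Translate $t_*$ to 0. Divide time, the metrics and $Q$ by $\tau$, and divide $u$ and $v$ by $\sqrt\tau$. We keep the same notation. Now $0<T\le1$, $Q_0\le1$, and $\delta=I(-3)-I(-1)$. The length of $\gamma$ tends to infinity. By (4.1),
$$\sup_{-3\le t\le0}\int(1-|V|^2)\,d\mu_t+\int_{-3}^0\!\int|\nabla^2v|^2d\mu_t\,dt\to0.\tag{6.3}$$

Fix $M\ge1$, and put $F=M(1-e^{-Q/M})$ and $F'=e^{-Q/M}=1-F/M$. Then $0\le F\le\min(Q,M)$ and $\Box F\ge|\partial F|^2/M-n-1$. By (2.4) and (6.1),
$$\sup_{-3\le t\le0}\int Q\,d\mu_t\le C_0,\qquad\int_{-3}^0\!\int|\partial u|^2d\mu_t\,dt\le C_0,\qquad\int_{-3}^0\!\int|\partial F|^2d\mu_t\,dt\le C_0M,\tag{6.4}$$
where $C_0$ depends only on $n$.

Norms of functions at time $t$ are taken with respect to $\mu_t$. Each $P_{s,t}$ is a contraction. We regard $D_jP_{s,t}$ as the integral operator with kernel $\operatorname{Re}\xi\,d\nu$ or $\operatorname{Im}\xi\,d\nu$, where $e=V(x)$. By (4.2),
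$$\|D_jP_{s,t}h\|_p\le C(t-s)^{-1/2}\|h\|_p\qquad(3/2\le p\le\infty).\tag{6.5}$$

### Step 3. An inequality in the direction $V$

**Claim.** *There are times $s\in[-3,-2]$ at which $\|\partial u\|_2^2\le4C_0$ and $\|\partial F\|_2^2\le4C_0M$, and such that, with $P=P_{s,-1}$, the function*
$$\Theta=2P\big(F'(D_1u-1)\big)+D_1P(D_1F)+D_2P(D_2F)$$
*satisfies $\|\Theta_+\|_{3/2}\to0$.*

Fix a base point $(x,-1)$, and apply Lemma 4.2 with $e=V(x)$. Taking $h=v$ in (4.5) gives $\int\langle B,V\rangle d\nu_s=|V(x)|^2$. Therefore, for $s\ge-3$, both $\int|B-V|^2d\nu_s$ and the right side of (4.6) are at most
$$\big(P_{-3,-1}|V|^2-|V|^2\big)(x).\tag{6.6}$$
The $\mu_{-1}$-integral of this function is $\delta$.

We have $dd^cF\le F'dd^cQ$ and $2\operatorname{Re}Bu-1\le|Bu|^2\le\omega_T(B,\bar B)$. With (6.1) and $|B|\le1$, this gives
$$2F'(\operatorname{Re}Bu-1)+F_{i\bar j}B^i\bar B^j\le-(T-s)F'\operatorname{Ric}(B,\bar B).\tag{6.7}$$
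We integrate against $\nu_s$, using the following two identities.

- We have $F_{i\bar j}B^i\bar B^j=\bar B(BF)-(\nabla_{\bar B}B)F$. By (4.5), the first term integrates to $\int(BF)\bar\xi\,d\nu_s$.
- Up to sign, $\operatorname{Ric}(B,\bar B)=\bar B^j[\nabla_i,\nabla_{\bar j}]B^i$. After one integration by parts, its contribution is at most
$$C\int|\nabla B|\big(|\nabla B|+|\partial F'|+|\partial\log K|\big)d\nu_s .$$

To justify this, first multiply (6.7) by $\zeta_k$. The extra terms are bounded by $C\int|\partial\zeta_k|(|\partial F|+|\nabla B|)d\nu_s$. For almost every $(x,s)$ they tend to zero, by Lemma 2.3 and (2.7).

Since $\operatorname{Re}\int(VF)\bar\xi\,d\nu_s=D_1P(D_1F)+D_2P(D_2F)$, replacing $B$ by $V$ yields
$$\Theta(x)\le C\int\Big[|B-V|\big(|\partial u|+|\partial F||\xi|\big)+|\nabla B|\big(|\nabla B|+|\partial F|+|\partial\log K|\big)\Big]d\nu_s .$$
Integrate in $x$ against $\mu_{-1}$, and in $s$ over $[-3,-2]$. For the resulting probability measure we have the following bounds.

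- By (6.6), $\|B-V\|_2^2\le\delta$ and $\|\nabla B\|_2^2\le\delta$. Also $|B-V|\le2$.
- By (6.4) and (4.2), $\|\partial u\|_2$, $\|\partial F\|_2$ and $\|\xi\|_4$ are bounded.
- By (4.7), whose left side is scale invariant, $\|\partial\log K\|_2^2\le C|\log\tau|$.

Hölder's inequality and (6.2) give $\int_{-3}^{-2}\|\Theta_+\|_1\,ds\to0$. By Chebyshev's inequality we can choose $s$ with the two gradient bounds and with $\|\Theta_+\|_1\to0$. By (6.5), $\Theta$ is bounded in $L^2$, so the claim follows by interpolation.

### Step 4. Translation in the direction $D_2$

Call a sequence of real functions *admissible* if it is bounded in $L^2$. Write $\approx$ when a difference tends to zero in $L^{3/2}$. Truncating an admissible sequence at a high level changes it by a uniformly small amount in $L^{3/2}$. By (6.5), it therefore suffices to check statements (a) and (c) below on uniformly bounded sequences $h$. The times in each expression stay a definite distance apart.

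**(a) Derivatives commute with the heat flow.** By (4.1), the Hermitian form
$$(g,g')\mapsto P\langle\partial g,\partial g'\rangle-\langle\partial Pg,\partial Pg'\rangle$$
is nonnegative. Cauchy–Schwarz with $g'=v$ gives
$$|VPg-PVg|^2\le(1-|V|^2)\,P|\partial g|^2 .$$
By (6.3), it follows that
$$D_jPg\approx PD_jg\qquad\text{whenever }\|\partial g\|_2\text{ is bounded}.\tag{6.8}$$
In particular $P_{r,t}D_jP_{s,r}h\approx D_jP_{s,t}h$ for admissible $h$. So in any composition of the operators $D_jP$, the intermediate times can be moved.

**(b) The two derivatives commute.** If $\|\partial g\|_2$ is bounded, then
$$D_1P_{r,t}D_2P_{s,r}g\approx D_2P_{r,t}D_1P_{s,r}g .$$
Indeed, by (a), (4.1) and (6.3), we may choose $r$ so that $g_r=P_{s,r}g$ has $\|\nabla^2g_r\|_2$ bounded and $\|\nabla^2v_r\|_2\to0$. For fixed $L$, put $\sigma=(1+|\partial g_r|^2/L)^{-1/2}$ and $h_j=\sigma D_jg_r$. Direct differentiation gives
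$$|\partial h_j|\le C\big(|\nabla^2g_r|+\sqrt L|\nabla^2v|\big),$$
$$|D_1h_2-D_2h_1|\le C\big((1-\sigma^2)|\nabla^2g_r|+\sqrt L|\nabla^2v|\big).$$
Also $\|1-\sigma^2\|_6\le CL^{-1/6}$, so $\|h_j-D_jg_r\|_{3/2}\le CL^{-1/6}$. Applying (6.8) to $h_1$ and $h_2$ shows that the two sides differ by at most $CL^{-1/6}+o(1)$. Let $L\to\infty$.

**(c) Derivatives along $\gamma$ integrate to boundary terms.** Recall that $D_1-\gamma'\to0$ in $L^2(\mu_0)$ and that the length of $\gamma$ tends to infinity. Hence
$$\int D_1P_{s,0}h\,d\mu_0\to0\quad(h\text{ admissible}),\qquad\int D_1P_{s,0}u\,d\mu_0\to\lambda .$$
For the second limit, $\|\partial P_{s,0}u\|_2$ is bounded by (4.1). In the original scale, $Pu(x_i)\to u(x_i)$ at both endpoints.

Now let $h$ be admissible at a time $\le-1$. Taking limits along a fixed free ultrafilter, define
$$m_k(h)=\lim\int(D_2P)^kh\,d\mu_0,\qquad\hat h(y)=\sum_{k\ge0}m_k(h)\frac{y^k}{k!}\quad(y\in\mathbb R).$$
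Each composition ends at time 0, and $m_0(h)=\lim\int Ph\,d\mu_0$. By (a), the intermediate times do not matter. Equal spacing and (6.5) give $|m_k(h)|\le(Ck)^{k/2}\limsup\|h\|_{3/2}$. So $\hat h$ is entire, and
$$|\hat h(y)|\le C(A)\limsup\|h\|_{3/2}\qquad(|y|\le A),\tag{6.9}$$
with $C(A)$ depending only on $A$.

By (a) and (b), any factor $D_1$ can be moved to the last position, where (c) applies. This gives
$$\hat1=1,\quad\widehat{Ph}=\hat h,\quad\widehat{D_2Ph}=\frac{d\hat h}{dy},\quad\widehat{D_1Ph}=0,\quad\widehat{D_2F}=\frac{d\hat F}{dy},\quad\widehat{D_1u}=\lambda.\tag{6.10}$$
In the last identity, the coefficients with $k\ge1$ vanish because $D_2Pu$ is admissible.

**(d) If $h\ge0$, then $\hat h\ge0$.** We may assume that $h$ is given at time $-1$. Fix $y$, divide $[-1,0]$ into $k$ equal steps, and on each step consider the operator $S=P+(y/k)D_2P$. Its norm on $L^{3/2}$ is at most $1+C/\sqrt k$, and its kernel is $(1+(y/k)\operatorname{Im}\xi)\,d\nu$.

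By (4.2), the negative part of this density has $L^3(\nu)$ norm at most $Ce^{-ck}$. So the product of the $k$ operators differs from a positivity-preserving operator by at most $Cke^{C\sqrt k-ck}$ in norm. Expanding the product and using (a), we obtain
$$\sum_{j=0}^k\binom kj\Big(\frac yk\Big)^jm_j(h)\ge-Cke^{C\sqrt k-ck}.$$
As $k\to\infty$, the left side tends to $\hat h(y)$ by dominated convergence. This proves (d).

### Step 5. Conclusion

By Step 3, (6.9) and (d), we have $\hat\Theta\le0$. By (6.4), $\|1-F'\|_6\le(C_0/M)^{1/6}$. Hence
$$\|(1-F')(D_1u-1)\|_{3/2}\le CM^{-1/6},$$
with $C$ independent of $M$. Therefore (6.9) and (6.10) give
$$\frac{d^2\hat F}{dy^2}\le2(1-\lambda)+C'(A)M^{-1/6}\qquad(|y|\le A).$$
We also know that $\hat F\ge0$ and $\hat F(0)\le C_0$.

Suppose $\lambda>1$. Choose $A$ with $(\lambda-1)A^2>2C_0$. Then choose $M$ so large that the second derivative is at most $1-\lambda$ on $[-A,A]$. This gives
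$$0\le\hat F(A)+\hat F(-A)\le2C_0-(\lambda-1)A^2<0,$$
a contradiction. ∎

## 7. Infinite time

Assume that $K_X$ is semiample, and let $m=\dim Y$. Move the time origin to a rational time inside the last stage. We may then take $\theta_0$ Kähler and $\chi=f^*\theta_Y$, with $\theta_Y$ a multiple of a Fubini–Study form. Suppose first that $m>0$.

### Step 1. Uniform bounds

Put $\phi=\varphi-m(t\log t-t)$. Then $\dot\phi=\log(\omega_t^n/t^m\Omega)$ and $\ddot\phi\le n/t$. For $t\ge1$ the total volume is comparable to $t^m$. Jensen's inequality gives $\int\dot\phi\,\Omega\le C$, and compactness of quasi-psh functions then gives $\sup\phi_t\le Ct$.

For $r=2^k$, (S3) provides $\eta_r=\theta_r+dd^c\phi'_r$ with $\eta_r^n\ge c\,r^m\Omega$ and $|\phi'_r|\le Cr$. On $[r,2r]$ we have $\theta_t\ge\theta_r$, so
$$\Box(\phi'_r-\phi)\le-\log(\eta_r^n/t^m\Omega)\le C .$$
Lemma 2.1 gives $\inf\phi_t\ge\inf\phi_r-Cr$ on this interval. Summing over $k$, we get $|\phi_t|\le Ct$. Semiconcavity now gives $|\dot\phi|\le C$ for $t\ge2$.

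For large $A$, the function $G=\log(t\operatorname{tr}\chi)-A\dot\phi$ satisfies $\Box G\le(1+Am)/t-\operatorname{tr}\chi$. This is negative where $G$ is large. Lemmas 2.1 and 2.4 give
$$\omega_t/t\ge c\,\chi.\tag{7.1}$$

### Step 2. Convergence of currents and volume forms

Let $\varepsilon=\varepsilon_j\to0$, and put $\omega^j_t=\varepsilon\,\omega_{t/\varepsilon}$ and $\phi^j_t=\varepsilon\,\phi_{t/\varepsilon}$. Along a subsequence, $\phi^j_t$ converges in $L^1$ for every $t>0$. The limit is bounded and $t\chi$-psh, so it equals $f^*\psi_t$ for a $t\theta_Y$-psh function $\psi_t$. By semiconcavity, $\dot\phi^j_t\to f^*\dot\psi_t$ in $L^1(\Omega)$ for almost every $t$. We claim that for such $t$,
$$c_0(t\theta_Y+dd^c\psi_t)^m=t^me^{\dot\psi_t}f_*\Omega,\qquad c_0=\binom nm\int_{\rm fibre}\theta_0^{n-m}.\tag{7.2}$$

Put $\omega=\omega_t^j$, $\omega'=\varepsilon\theta_0+f^*(t\theta_Y+dd^c\psi_t)$ and $w=\phi^j_t-f^*\psi_t$. With $S=\varepsilon^{m-n}\sum_k\omega^k\wedge\omega'^{\,n-1-k}$, we have
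$$0\le\int i\partial w\wedge\bar\partial w\wedge S=\varepsilon^{m-n}\int w\,(\omega'^n-\omega^n).$$
Since $\varepsilon^{m-n}\omega^n\le C\Omega$, the integral of $w$ against this measure tends to zero. The measures $\varepsilon^{m-n}\omega'^n$ converge in total variation to
$$\binom nm\theta_0^{n-m}\wedge f^*(t\theta_Y+dd^c\psi_t)^m .$$
Moreover $w$ is bounded and $\limsup w\le0$ pointwise. By Fatou's lemma, the energy of $w$ above tends to zero.

For a smooth function $g$ pulled back from $Y$, we have $\int i\partial g\wedge\bar\partial g\wedge S\le C\int\chi\wedge S\le C$. Cauchy–Schwarz therefore gives $\varepsilon^{m-n}\int g\,(\omega^n-\omega'^n)\to0$. This proves (7.2).

Now put $p_t=\psi_t/t$ and $g_t=t\dot p_t$. Both are bounded, and $c_0(\theta_Y+dd^cp)^m=e^{p+g}f_*\Omega$. Consider the strictly concave functional
$$\mathcal D(p)=c_0E(p)-\int e^pf_*\Omega ,$$
where $E$ is the primitive of the Monge–Ampère operator. Its maximizer $p_{\rm can}$ is the potential of $\omega_{\rm can}$. The function $\mathcal D(p_t)$ is bounded and locally Lipschitz, and almost everywhere
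$$t\frac d{dt}\mathcal D(p_t)=\int g(e^g-1)e^pf_*\Omega\ge0 .$$
Hence $g_{t_k}\to0$ in $L^2(f_*\Omega)$ along some sequence $t_k\downarrow0$. By concavity,
$$\mathcal D(p_{\rm can})-\mathcal D(p_{t_k})\le\int(p_{\rm can}-p_{t_k})(e^{g_{t_k}}-1)e^{p_{t_k}}f_*\Omega\to0 .$$
Monotonicity forces $p_t=p_{\rm can}$ for all $t$.

The limit is thus independent of the subsequence and linear in $t$. So the time derivatives converge at every $t$, and
$$\omega_t/t\to f^*\omega_{\rm can}\text{ as currents},\qquad t^{-m}\omega_t^n\to e^{p_{\rm can}\circ f}\,\Omega\text{ in total variation}.\tag{7.3}$$
By (7.1), $\omega_{\rm can}\ge c\,\theta_Y$. Theorem 3.1 shows that its completion is homeomorphic to $Y$.

### Step 3. Convergence of horizontal metrics

Shrink $Y^\circ$ so that $N=X_{\rm reg}\cap f^{-1}(Y^\circ)\to Y^\circ$ is a surjective submersion with connected fibres. Let $\mu_t$ now denote the normalized volume measure, and let $\mu_\infty$ be its limit. Let $\lambda_1,\dots,\lambda_m$ be the nonzero eigenvalues of $f^*\omega_{\rm can}$ relative to $\omega_t/t$. Intersection numbers give
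$$\int\sum_k\lambda_k\,d\mu_t\to m.$$

The numbers $\lambda_k^{-1}$ are the eigenvalues, relative to $\omega_{\rm can}$, of the quotient metric induced by $\omega_t/t$. So $\sum\lambda_k^{-1}$ is at most the trace of $\omega_t/t$ on a fixed smooth horizontal distribution. By (7.3), this trace converges weakly to $m$. For a compactly supported cutoff $0\le\zeta\le1$ we obtain
$$\limsup_{t\to\infty}\int\sum_k(\lambda_k+\lambda_k^{-1}-2)\,d\min(\mu_t,\zeta\mu_\infty)\le2m\Big(1-\int\zeta\,d\mu_\infty\Big).$$
Letting $\zeta\uparrow1$ shows that $\lambda_k\to1$ in measure. Since $\int\sum\lambda_k\,d\mu_t\to m$, it follows that
$$\int\sum_k(\lambda_k-1)_+\,d\mu_t\to0.\tag{7.4}$$

### Step 4. Gromov–Hausdorff convergence

By Step 1 and Lemma 2.2, the flows $\omega^j_t$, $t\in[\frac12,1]$, satisfy Lemma 2.5 uniformly. Fix $y\in Y^\circ$, put $u=d_{\rm can}(y,f(\cdot))$, and let $w_t=P^j_{1-\delta,t}u$. By (4.1), (2.7) and (7.4), for fixed $\delta$ and $j\to\infty$,
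$$\sup|\partial w_1|^2\le(1-\delta)^{-1}+o(1).$$
Integration by parts, justified by Lemma 2.3, gives
$$\frac d{dt}\int(w_t-u)^2(\omega^j_t)^n\le\int\big(|\partial u|^2+\kappa(w_t-u)^2\big)(\omega^j_t)^n\le C\operatorname{Vol}.$$
So $\|w_1-u\|_{L^2(\Omega)}^2\le C\delta$. Letting $\delta\to0$ slowly verifies hypothesis (2) of Lemma 5.1, and (7.3) is hypothesis (1). This proves (C) for $m>0$.

### Step 5. The case $m=0$

Here $\chi=0$. Normalize $\Omega=\omega_{\rm CY}^n$, where $\omega_{\rm CY}$ is the Ricci-flat current in the class of the flow. Comparison with its potential bounds $\varphi$ for all time. Since $\ddot\varphi\le n/t$, we get $|\dot\varphi|\le Ct^{-1/2}$ for large $t$.

The argument for (2.8) now gives $\omega_t\to\omega_{\rm CY}$ and $\omega_t^{n-1}\to\omega_{\rm CY}^{n-1}$ in $L^1$. In particular, (7.4) holds for the eigenvalues of $\omega_{\rm CY}$ relative to $\omega_t$. Lemma 2.1, applied to $\log\operatorname{tr}\theta_0-A\varphi$, gives $\omega_t\ge c\,\theta_0$ uniformly. So Theorem 3.1 applies to $\omega_{\rm CY}$.

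Step 4, with $f$ replaced by the identity and rescalings replaced by time translations, shows that $(X,\omega_t)$ converges to the completion of $\omega_{\rm CY}$. In particular $(X,\omega_t/t)$ converges to a point. This completes the proof of **(C)** and of the Main Theorem. ∎
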